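\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Pt}{\widetilde{\mathcal{P}}}
\newcommand{\Lwt}{\mathcal{L}_{\mathrm{wt}}}
\newcommand{\lwt}{\lambda_{\mathrm{wt}}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\rO}{\mathrm{O}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{thm}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bfseries Selection of pattern-forming fronts: marginal stability,\\[2pt] logarithmic delays, and wavenumbers in the wake}
\end{center}
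\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the marginal stability conjecture for invasion fronts that leave a diffusively stable periodic pattern in their wake. The result applies to general parabolic and partly parabolic systems on the line and assumes only existence and marginal spectral stability of the front. The front may be pulled or pushed, and stationary or time-periodic in the comoving frame. It attracts an open set of initial data containing functions that vanish on a half-line, and the local wavenumber converges uniformly in the wake. For pulled fronts we identify the logarithmic corrections to position and phase. The proof uses a far-field/core decomposition of the period map and an energy estimate for the wavenumber. As applications, we obtain selection of the pulled pattern-forming fronts in the FitzHugh--Nagumo system, and of the critical Ginzburg--Landau front from complex-valued steep data.
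\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state often spreads as a front that deposits a periodic pattern. Such fronts typically exist for a continuum of speeds and wavenumbers, but one particular speed and one particular wavenumber are observed. The \emph{marginal stability conjecture} \cite{DeeLanger,vS} explains this: a front whose spectrum, in an optimal exponential weight, just touches the imaginary axis should be \emph{selected}. This means that it attracts an open set of initial data that includes \emph{steep} data, which vanish for large $x$. The front is called \emph{pulled} if the marginal spectrum is essential spectrum of the leading edge, and \emph{pushed} if it is point spectrum. A recent survey is \cite{AHSreview}.

For the Fisher--KPP equation, selection and the delay $\frac32\log t$ are classical \cite{Bramson,HNRR}. Without comparison principles, the conjecture was proved for pulled fronts with a constant, exponentially stable wake by Avery and Scheel \cite{AS} and Avery \cite{Avery}. Less is known when the wake is a pattern. Eckmann and Schneider \cite{ES} proved stability of time-periodic fronts that are faster than the selected one. Avery, Carter, and de Rijk \cite{ACR} proved selection of the uniformly translating \emph{pushed} fronts in the FitzHugh--Nagumo system. For the \emph{pulled} fronts of that system, existence \cite{CS}, marginal spectral stability \cite{ACRSspec}, and nonlinear stability against localized perturbations \cite{ACRS} are known. These perturbations must leave the tail of the front intact, which excludes steep data. The same is true for the Ginzburg--Landau equation \cite{ASGL}.

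The difficulty in the pulled case comes from the logarithmic delay. The front drags the phase of the pattern by an amount of order $\log t$, so the wake does not stay close to any fixed wave train. The wake also has no spectral gap that could absorb this forcing. In this paper,
\begin{itemize}
\item we prove selection of pulled pattern-forming fronts from spectral assumptions alone;
\item we allow fronts that are time-periodic in the comoving frame, both pulled and pushed;
\item we prove convergence of the local wavenumber, uniformly in the entire wake.
\end{itemize}
An informal version of Theorems~\ref{t:pulled} and~\ref{t:pushed} reads as follows.

\medskip\noindent
\textbf{Theorem} (Marginal stability implies selection). \emph{A marginally spectrally stable front that creates a diffusively stable wave train with outgoing group velocity is selected. Its position is $ct-\frac{3}{2\eta}\log t+x_\infty+\mathrm{o}(1)$ if it is pulled with decay rate $\eta$, and $ct+x_\infty+\mathrm{o}(1)$ if it is pushed.}
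\medskip

Our starting point is an idea of Avery, Holzer, and Scheel \cite{AHS}. They split a front into an explicit tail $(\alpha\xi+\beta)e^{\nu\xi}$ and a localized core. After adding the far-field parameters, the eigenvalue problem becomes a Fredholm problem that is analytic in $\sqrt\lambda$, and it degenerates when $\alpha=0$. They use this to locate the transition between pushed and pulled fronts. We use the coefficient $\alpha$ in the initial-value problem, in two ways. Its nonvanishing makes a bordered period map invertible, which gives linear decay. The corresponding coefficient of the actual solution then determines the position and phase of the front at each time.

Several other ingredients have precedents. The view of the leading edge as a diffusion with a Dirichlet condition is from \cite{EvS,HNRR}, and the logarithmic corrections for pattern-forming fronts were derived formally in \cite{SSES}. Transforming the weighted equation on the whole line, with the nonlinearity as a localized source, is reminiscent of \cite{BBD}. In the wake we use the modulation ansatz, mode filters, and damping estimates of \cite{DSSS,JNRZ}, together with the standard $L^2$ estimate for viscous conservation laws. Weighted and unweighted norms were combined for pattern-forming fronts in \cite{ES}.

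\paragraph{Setup.} We consider
\begin{equation}\label{e:sys}
u_t=\PP(\partial_x)u+f(u),\qquad u=(u^1,u^2)\in\R^{n_1}\times\R^{n_2},\qquad \PP(\partial_x)u=\Big(\sum_{j=1}^{2m}P_j\partial_x^ju^1,\,0\Big),
\end{equation}
where $n_1\geq1$, the matrix $(-1)^m(P_{2m}+P_{2m}^T)$ is negative definite, $f$ is smooth, and $f(0)=0$. The system is parabolic if $n_2=0$. If $n_2>0$ we require $f^2(u)=f^2(u^1,0)-\gamma_0u^2$ for some $\gamma_0>0$, as in the FitzHugh--Nagumo system. We write $\langle x\rangle=(1+x^2)^{1/2}$ and fix a smooth monotone $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

\paragraph{The front and its wake.} Throughout, $\xi=x-ct$.

\begin{hyp}[Pattern-forming front]\label{h:front}
For some $c>0$, \eqref{e:sys} has a solution $U(\xi,t)$ that is bounded with all its derivatives, is $T_0$-periodic in $t$, and tends to $0$ as $\xi\to\infty$, uniformly in $t$. There is also a solution $p(x-c_pt)$, with $p$ smooth, nonconstant, and $L$-periodic, such that for some $\mu>0$
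\begin{equation}\label{e:left}
U(\xi,t)=p(\xi+(c-c_p)t)+\rO(e^{\mu\xi}),\qquad\xi\to-\infty.
\end{equation}
If $n_2>0$, we assume $c_p\neq0$.
\end{hyp}

If $U$ is independent of $t$, we call it \emph{rigid} and set $r=1$; in this case $c_p=c$. Otherwise we call it \emph{modulated} and set $r=2$. Its translates are
\[
U_g(\xi,t)=U(\xi-\sigma,t+\vartheta),\qquad g=(\sigma,\vartheta).
\]
We take $\vartheta=0$ in the rigid case, so that $g\in\R^r$. The stability of $p$ is described by the Bloch operators $\Lwt(\ell)=\PP(\partial+i\ell)+c_p(\partial+i\ell)+f'(p)$ on $L^2(\R/L\Z)$.

\begin{hyp}[Stable, outgoing wake]\label{h:wake}
There is $\theta>0$ such that $\Re\,\mathrm{spec}\,\Lwt(\ell)\leq-\theta\ell^2$ for $|\ell|\leq\pi/L$. The only spectrum of $\Lwt(0)$ on $i\R$ is the algebraically simple eigenvalue $0$. Its continuation $\lwt(\ell)=i(c_p-c_g)\ell+\rO(\ell^2)$ has group velocity $c_g<c$.
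\end{hyp}

\paragraph{Marginal stability.} The linearization at the front is
\begin{equation}\label{e:lin}
v_t=\PP(\partial_\xi)v+cv_\xi+f'(U(\xi,t))v.
\end{equation}
We denote its evolution by $S(t,t_0)$ and its period map by $\Phi=S(T_0,0)$. For $0<\kappa<\eta$ and small $a$, set
\[
\varpi_a(\xi)=\max\{e^{\kappa\xi},e^{(\eta+a)\xi}\},\qquad\|v\|_a=\|\varpi_av\|_{L^2},
\]
and let $X_a$ be the corresponding space. In the weight $e^{\eta\xi}$, the linearization at $u=0$ has the symbol
\[
A(k)=\PP(ik-\eta)+c(ik-\eta)+f'(0).
\]

\begin{hyp}[Pulled front]\label{h:pulled}
There are $\eta>0$ and $k_0,\omega\in\R$, with $\omega=k_0=0$ in the rigid case and $\omega T_0\in2\pi\Z\setminus\{0\}$ in the modulated case, such that the following hold.
\begin{enumerate}
\item[(i)] $A(k_0)$ has the algebraically simple eigenvalue $i\omega$. It continues to an eigenvalue $i\omega+\Lambda(k)$ of $A(k_0+k)$, where $\Lambda(k)=-Dk^2+\rO(k^3)$ and $\Re D>0$. Every eigenvalue $\lambda$ of $A(k)$, $k\in\R$, with $(\lambda,k)\neq\pm(i\omega,k_0)$ has $\Re\lambda<0$.
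\item[(ii)] For $\nu=ik_0-\eta$, an eigenvector $\e_0\neq0$ of $A(k_0)$ for $i\omega$, and some vector $\e_1$ (both real in the rigid case),
\begin{equation}\label{e:tail}
U(\xi,t)=\Re\big[(\xi\e_0+\e_1)e^{\nu\xi+i\omega t}\big]+\rO(e^{-(\eta+\mu)\xi}),\qquad\xi\to\infty.
\end{equation}
\item[(iii)] For some $\kappa\in(0,\eta)$, \eqref{e:lin} has no nonzero solution $e^{\lambda t}v(\xi,t)$ with $\Re\lambda\geq0$, with $v$ $T_0$-periodic in $t$, and with $\varpi_0v$ bounded.
\end{enumerate}
\end{hyp}

Condition (i) says that $c$ is the linear spreading speed, given by a simple pinched double root. Condition (ii) says that the linear term in the tail is present, so that we are away from the transition studied in \cite{AHS}. Condition (iii) excludes unstable eigenvalues and a resonance at the origin. It persists when $\kappa$ is decreased. For rigid fronts, Fourier expansion in $t$ shows that it suffices to check it for $t$-independent $v$.

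\begin{hyp}[Pushed front]\label{h:pushed}
For some $\eta>0$, all eigenvalues of $A(k)$, $k\in\R$, have negative real part, and $U=\rO(e^{-(\eta+\mu)\xi})$ as $\xi\to\infty$. For all small $\kappa>0$, the only eigenvalue of $\Phi$ on $X_0$ in $\{|z|\geq1\}$ is $z=1$, and its generalized eigenspace is spanned by $U_\xi(\cdot,0)$ and $U_t(\cdot,0)$.
\end{hyp}

\paragraph{Main results.} We measure perturbations of the initial data in the norm
\[
\|v\|_{\mathcal X}=\|(1+\langle x\rangle^3e^{\eta x})v\|_{H^{40m+1}}.
\]

\begin{thm}[selection --- pulled fronts]\label{t:pulled}
Assume Hypotheses~\ref{h:front}, \ref{h:wake}, and~\ref{h:pulled}. Let $T$ be sufficiently large and
\begin{equation}\label{e:data}
u_0(x)=U(x,0)\,e^{-\chi(x)x^2/(4T)}+v_0(x),\qquad\|v_0\|_{\mathcal X}<1/T.
\end{equation}
Then the solution of \eqref{e:sys} with data $u_0$ is global and bounded. There are constants $\sigma_\infty,\vartheta_\infty$ such that, with $g_*=(\sigma_*,\vartheta_*)$ given by
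\[
\sigma_*(t)=-\frac{3}{2\eta}\log t+\sigma_\infty,\qquad\vartheta_*(t)=-\frac{3k_0}{2\eta\omega}\log t+\vartheta_\infty\quad(\vartheta_*=0\text{ in the rigid case}),
\]
we have, for every $R>0$,
\begin{equation}\label{e:conv}
\sup_{\xi\geq\sigma_*(t)-R}|u(x,t)-U_{g_*(t)}(\xi,t)|=\rO(t^{-5/16}),\qquad t\to\infty.
\end{equation}
Moreover, there is a phase $\phi(x,t)$ such that, as $t\to\infty$ and uniformly in $\xi\leq\sigma_*(t)$,
\begin{equation}\label{e:wakeconv}
\phi_x(x,t)\to0,\qquad|u(x,t)-p(x-c_pt+\phi(x,t))|\leq Ce^{\mu(\xi-\sigma_*(t))}+\mathrm{o}(1).
\end{equation}
\end{thm}

\begin{thm}[selection --- pushed fronts]\label{t:pushed}
Assume Hypotheses~\ref{h:front}, \ref{h:wake}, and~\ref{h:pushed}. Let $u_0=U(\cdot,0)+v_0$ with $\|v_0\|_{\mathcal X}$ sufficiently small. Then the solution is global and bounded. For some constant $g_*\in\R^r$, \eqref{e:wakeconv} holds, and the left side of \eqref{e:conv} decays exponentially.
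\end{thm}

In both theorems the admissible data form an open ball. Multiplying its center by $1-\chi(x-R)$ changes it by $\mathrm{o}(1)$ in $\mathcal X$ as $R\to\infty$. Each ball therefore contains steep data, and the fronts are selected. By \eqref{e:wakeconv}, so is the wavenumber of $p$.

Sections~\ref{s:prelim} and~\ref{s:linear} contain the linear theory, and Section~\ref{s:wake} treats the wake. We prove the theorems in Sections~\ref{s:pulled} and~\ref{s:pushed}, and verify the hypotheses in two models in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

We write $\|\cdot\|$ for the norm of $L^2(\R)$, $\hat w(k)=\int e^{-ik\xi}w\,d\xi$, and $\mathcal F^{-1}$ for the inverse transform. The letter $\theta$ denotes small positive constants. These, and the constants in $\lesssim$, do not depend on $T$, $v_0$, or the quantities $\delta$ and $t_*$ below. By interpolation, after decreasing $\mu$, the asymptotics of $U$ may be differentiated any number of times. For $h\in\R^r$ we set
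\[
Z_h=h\cdot\partial_gU_g|_{g=0},
\]
which is a periodic solution of \eqref{e:lin}.

\subsection{Weights and asymptotic operators}

Let $\rho$ be a positive weight such that $\log\rho$ is Lipschitz. Mollifying $\log\rho$ and using G\aa rding's inequality gives
\begin{equation}\label{e:W}
\|\rho S(t,t_0)v\|\leq Ce^{C(t-t_0)}\|\rho v\|,
\end{equation}
where $C$ depends on $\rho$ only through the Lipschitz constant. The same holds with any bounded potential in place of $f'(U)$. The operator $\varpi_a\Phi\varpi_a^{-1}$, with $\varpi_a=\varpi_0e^{a\max(\xi,0)}$, is thus locally bounded and weakly analytic in $a\in\C$. In particular it is norm continuous in $a$.

Let $\Phi_+$ and $\Phi_-$ be the period maps of \eqref{e:lin} with $U$ replaced by $0$ and by $p(\xi+(c-c_p)t)$, respectively. In the weight $e^{(\eta+a)\xi}$, $\Phi_+$ is the Fourier multiplier $e^{T_0A(k+ia)}$.

\begin{lemma}\label{l:asym}
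\begin{enumerate}
\item[(i)] For all small $\kappa>0$, $\Phi_-$ has spectral radius less than $1$ in the norm $\|e^{\kappa\xi}\cdot\|$.
\item[(ii)] For $|z|\geq1$, $z\neq1$, the matrix $(z-e^{T_0A(k)})^{-1}$ is bounded on $k\in\R$. In the pushed case this also holds for $z=1$.
\item[(iii)] In the pulled case, for small $\eps>0$, $(1-e^{T_0A(k)})^{-1}$ is bounded on the strip $|\Im k|\leq\eps$ outside any neighborhood of $\pm k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By parabolic smoothing of the first component, $e^{\Lwt(\ell)}$ is analytic in $\ell\in\C$, and for real $\ell$ it is the sum of a compact operator and a strict contraction. Its spectrum near and outside the unit circle therefore consists of isolated eigenvalues, which come from eigenvalues of $\Lwt(\ell)$.

The weight replaces $\ell$ by $\ell+i\kappa$, and the change to the frame of speed $c$ adds $-(c-c_p)\kappa$ to all growth rates. For small $\ell$ and $\kappa$, the critical growth rate is
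\[
\Re\lwt(\ell+i\kappa)-(c-c_p)\kappa\leq-\theta\ell^2-(c-c_g)\kappa+C\kappa(|\ell|+\kappa)\leq-\tfrac12(c-c_g)\kappa.
\]
The rest of the spectrum stays uniformly stable for small $\kappa$. Compactness in $\ell$ gives uniform exponential decay on the fibers, and the Bloch transform gives (i).

(ii), (iii) For small $|\Im k|$ and large $|k|$,
\[
\Re\langle A(k)v,v\rangle\leq-\theta|k|^{2m}|v^1|^2-\gamma_0|v^2|^2+C|v^1||v|\leq-\theta|v|^2.
\]
For bounded $k$ the claims follow from the assumptions on the eigenvalues of $A$, since $k=0$ is an isolated zero of $\Lambda$.
\end{proof}

From now on, $\kappa\leq\min(\mu,\eta/2)$ is fixed so small that Lemma~\ref{l:asym}(i) and the spectral hypothesis hold for it and for all smaller values. In the pulled case we fix $\eps\in(0,\eta/8]$ as in (iii). In the pushed case we set $\eps=0$.

\subsection{Fredholm properties and the kernel}

\begin{lemma}\label{l:fred}
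The operator $z-\Phi$ has closed range and finite-dimensional kernel on $X_0$ if $|z|\geq1$ and $z\neq1$, and on $X_{-\eps}$ if $z=1$.
\end{lemma}

\begin{proof}
Let $X_a$ be the space in question. If the claim fails, there are $v_j\rightharpoonup0$ with $\|v_j\|_a=1$ and $(z-\Phi)v_j\to0$. By smoothing, $(S(t,0)v_j)^1\to0$ in $L^2_{\rm loc}$ for each $t>0$. Hence $v_j^1\to0$ in $L^2_{\rm loc}$. Variation of constants in the second component gives
\[
zv_j^2-e^{-\gamma_0T_0}v_j^2(\cdot+cT_0)\to0\quad\text{in }L^2_{\rm loc}.
\]
The shift does not increase $\|\cdot\|_a$, so iterating this relation shows that $v_j^2\to0$ in $L^2_{\rm loc}$.

We can thus write $v_j=v_j^-+v_j^++\mathrm{o}(1)$ with $v_j^\pm$ supported in $\pm\xi\geq R_j$, where $R_j\to\infty$. Apply \eqref{e:W} with $\rho=\varpi_a\exp(\mathrm{dist}(\xi,\{\pm\xi\geq R_j\}))$. It shows that, for $t\leq T_0$, $S(t,0)v_j^\pm$ is supported in $\pm\xi\geq R_j/2$ up to $\mathrm{o}(1)$. Therefore $(z-\Phi)v_j^\pm\to0$ for each sign, and Duhamel's formula gives $(z-\Phi_\pm)v_j^\pm\to0$ in $X_a$. The norm of $X_a$ dominates the norms with weights $e^{\kappa\xi}$ and $e^{(\eta+a)\xi}$, and it equals them on $v_j^-$ and $v_j^+$, respectively. Lemma~\ref{l:asym} now gives $v_j^\pm\to0$, a contradiction.
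\end{proof}

In the pulled case, define
\[
\beta(g)=-\nu\sigma+i\omega\vartheta.
\]
This is a real-linear isomorphism from $\R^r$ onto $\R$ if $r=1$, and onto $\C$ if $r=2$. The shift $g$ multiplies the linear term in \eqref{e:tail} by $e^{\beta(g)}$. Hence
\begin{equation}\label{e:Z}
e^{\eta\xi}Z_h=\Re\big[\beta(h)\,\xi\,\e_0e^{i(k_0\xi+\omega t)}\big]+\rO(1),\qquad\xi\geq0.
\end{equation}
For small $k\in\C$, let $\e(k)$ be the image of $\e_0$ under the spectral projection of $A(k_0+k)$ for $i\omega+\Lambda(k)$. Let $\e^*(k)$ be the left eigenvector with $\e^*(k)\e(k)=1$. Both are analytic in $k$. If $r=2$ and $k_0=0$, then $\bar\e_0$ is an eigenvector of $A(0)$ for $-i\omega$. Thus
\begin{equation}\label{e:orth}
r=2\quad\Longrightarrow\quad k_0\neq0\ \text{ or }\ \e^*(0)\bar\e_0=0.
\end{equation}

\begin{lemma}\label{l:kernel}
In the pulled case, $z-\Phi$ is invertible on $X_0$ for $|z|\geq1$, $z\neq1$. The kernel of $1-\Phi$ on $X_{-\eps}$ is the complex span of the functions $Z_h(0)$.
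\end{lemma}

\begin{proof}
In Hypothesis~\ref{h:pulled}(iii), boundedness of $\varpi_0v$ follows from a uniformly local $L^2$ bound in $(\xi,t)$. To see this, use interior parabolic regularity for $v^1$ and integrate along characteristics for $v^2$. In particular $z-\Phi$ is injective on $X_0$ for $|z|\geq1$. By Lemma~\ref{l:fred}, its index is constant on the connected set $\{|z|\geq1\}\setminus\{1\}$, and the index is zero for large $z$. This proves the first claim.

Let $v$ be a periodic solution of \eqref{e:lin} in $X_{-\eps}$, and set $\mathcal V=f'(U)-f'(0)$. Then $w=e^{\eta\xi}v$ solves $w_t=A(-i\partial_\xi)w+H$, where $H=e^{\eta\xi}\mathcal Vv$ satisfies $e^{2\eps|\xi|}H\in L^2$. The temporal Fourier coefficients, with frequencies $\omega_j=2\pi j/T_0$, obey
\[
\hat w_j(k)=(i\omega_j-A(k))^{-1}\hat H_j(k),\qquad\Im k=-\eps.
\]
The inverse equals $(1-e^{T_0A})^{-1}\int_0^{T_0}e^{t(A-i\omega_j)}dt$, so Lemma~\ref{l:asym}(iii) bounds it uniformly in $j$ away from $\pm k_0$. Its only singularities in the strip are double poles at $(\omega_j,k)=\pm(\omega,k_0)$. Their leading coefficients have ranges spanned by $\e_0$ and $\bar\e_0$.

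Moving the contour to $\Im k=\eps$, we find that $w$ is a linear combination of $\xi\e_0e^{i(k_0\xi+\omega t)}$ and its conjugate, plus a bounded function, plus an element of $e^{-\eps\xi}L^2$. By \eqref{e:Z}, subtracting a complex combination of the $Z_h$ from $v$ removes the growing terms. The difference vanishes by Hypothesis~\ref{h:pulled}(iii).
\end{proof}

\subsection{Regularity and coordinates near the front}

Let $u$ be the solution with data as in either theorem. It exists locally in time with $u-U\in C_tH^{40m+1}$, and it continues as long as it stays bounded. Since $u$ solves a linear equation with the potential $\int_0^1f'(su)\,ds$, \eqref{e:W} gives $\langle\xi\rangle^3e^{\eta\xi}u\in C_tL^2$. We fix $K=\|U\|_\infty+2\|p\|_\infty+2$.

\begin{lemma}\label{l:reg}
If $|u|\leq K$ on $[0,t_*]$, then $\|u(t)\|_{W^{40m,\infty}}\lesssim1$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
The data are uniformly bounded in $W^{40m,\infty}$. Suppose that $u$ is bounded in $W^{j,\infty}$ with $j<40m$. The parabolic semigroup gains one derivative at the integrable cost $t^{-1/(2m)}$. Duhamel's formula on $[\max(0,t-1),t]$ therefore bounds $u^1(t)$ in $W^{j+1,\infty}$. The equation $u^2_t=-\gamma_0u^2+f^2(u^1,0)$ then bounds $u^2$ in the same space.
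\end{proof}

We write $\|v\|_{a,\sigma}=\|\varpi_a(\cdot-\sigma)v\|$. These norms are uniformly equivalent when $\sigma$ varies over an interval of length one.

\begin{lemma}\label{l:mod}
There are $0\leq\zeta_0\in C_c^\infty(\R)$ and $\delta_1,\delta_2>0$ with the following property. If $\|u(t)-U_{g'}(t)\|_{-\eps,\sigma'}\leq\delta_1$, then
\begin{equation}\label{e:phase}
\int\zeta_0(\xi-\sigma)\,(u-U_g)\cdot\partial_gU_g\,d\xi=0
\end{equation}
has a unique solution $g=g(t)$ with $|g-g'|\leq\delta_2$. With $d(t)=\|u(t)-U_{g(t)}(t)\|_{-\eps,\sigma(t)}$, we have
\begin{equation}\label{e:mod}
d(t)+|g(t)-g'|\lesssim\|u(t)-U_{g'}(t)\|_{-\eps,\sigma'}.
\end{equation}
As long as $d$ is small and $|u|\leq K$, $g$ continues as a $C^1$ function of $t$, and $|\dot g|\lesssim d$.
\end{lemma}

\begin{proof}
Suppose that $Z_h(t)=0$ for some $t$ and some $h\neq0$. By uniqueness and periodicity, $Z_h\equiv0$, so $U$ is invariant under all shifts in the direction $h$. If $h$ has a spatial component, this contradicts the limits of $U$ at $\pm\infty$. Otherwise $U$ is independent of $t$ although $r=2$, which is also a contradiction.

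By periodicity we can therefore choose $\zeta_0$ such that $\int\zeta_0|Z_h(t)|^2\geq\theta|h|^2$ for all $t$. The implicit function theorem gives $g$ and \eqref{e:mod}. The function $v=u-U_g$ solves
\[
v_t=(\PP+c\partial_\xi)v+f(U_g+v)-f(U_g)-\dot g\cdot\partial_gU_g.
\]
Differentiating \eqref{e:phase} in $t$ and integrating by parts gives $|\dot g|\lesssim d+d|\dot g|$.
\end{proof}

\section{Linear decay}\label{s:linear}

In this section the front is pulled. We show that localized perturbations decay at an integrable rate, and that nonlocalized perturbations act, to leading order, as translations.

\begin{prop}\label{p:lin}
There is $b_0>0$ such that the following holds for $\Delta=t-t_0\geq0$ and $b=b_0\langle\Delta\rangle^{-1/2}$. For $v\in X_\eps$,
\begin{equation}\label{e:dec1}
\|S(t,t_0)v\|_{-\eps}\lesssim\langle\Delta\rangle^{-3/2}\|v\|_\eps.
\end{equation}
For real $v\in X_{-b}$ there is $h\in\R^r$ with
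\begin{equation}\label{e:dec2}
|h|\lesssim\langle\Delta\rangle^{-3/4}\|v\|_{-b},\qquad\|S(t,t_0)v-Z_h(t)\|_{-\eps}\lesssim\langle\Delta\rangle^{-5/4}\|v\|_{-b}.
\end{equation}
\end{prop}

We use the far-field/core decomposition of \cite[\S2.2, \S5.1]{AHS} in dual form. There, far-field unknowns are added to a strongly weighted space. Here we work in the weakly weighted space $X_{-\eps}$ and add $r$ far-field conditions.

\subsection{Far-field conditions}

For small $k\in\C$, define
\begin{equation}\label{e:M}
M_kv=\e^*(k)\int_\R e^{\eta\xi-i(k_0+k)\xi}v\,d\xi,\qquad\text{so that}\quad|M_kv|\lesssim(a-\Im k)^{-1/2}\|v\|_a\quad\text{if }\Im k<a.
\end{equation}
Along solutions of \eqref{e:lin} in such a space $X_a$, we have $\frac{d}{dt}M_kv=(i\omega+\Lambda(k))M_kv+M_k(\mathcal Vv)$. Integrating over one period gives
\begin{equation}\label{e:N}
M_k\big(e^{T_0\Lambda(k)}-\Phi\big)v=N_kv:=-\int_0^{T_0}e^{(i\omega+\Lambda(k))(T_0-t)}M_k\big(\mathcal V(t)S(t,0)v\big)\,dt.
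\end{equation}
Since $\mathcal V$ maps $X_{-\eps}$ to $X_\eps$, the functional $N_k$ is bounded on $X_{-\eps}$ and analytic in a full neighborhood of $k=0$.

\begin{lemma}[Projections]\label{l:proj}
We have $N_0Z_h(0)=T_0D\beta(h)/r$.
\end{lemma}

\begin{proof}
Take $k=-is$ with $s>0$ small. Since $Z_h(0)\in X_{-s/2}$ and $\Phi Z_h(0)=Z_h(0)$, \eqref{e:N} gives
\[
N_kZ_h(0)=(T_0Ds^2+\rO(s^3))\,M_kZ_h(0).
\]
By \eqref{e:Z}, $M_kZ_h(0)=\beta(h)/(rs^2)+\rO(s^{-1})$. When $r=2$, the conjugate term contributes only to the error, by \eqref{e:orth}. Now let $s\to0$.
\end{proof}

Let $k(\gamma)=-i\gamma/\sqrt D+\rO(\gamma^2)$ be the analytic solution of $\Lambda(k)=\gamma^2$. Since $|\arg\sqrt D|<\pi/4$,
\begin{equation}\label{e:sector}
\Im k(\gamma)\leq-\theta|\gamma|\qquad\text{for small $\gamma$ with }|\arg\gamma|\leq\pi/4+\theta.
\end{equation}
Define $\mathbf M_\gamma v=M_{k(\gamma)}v$ if $r=1$, and $\mathbf M_\gamma v=(M_{k(\gamma)}v,\overline{M_{k(\bar\gamma)}\bar v})$ if $r=2$. Define $\mathbf N_\gamma$ from $N_k$ in the same way. The bordered operator
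\[
\mathcal T(\gamma)=\big(e^{T_0\gamma^2}-\Phi,\ \mathbf N_\gamma\big):X_{-\eps}\to X_{-\eps}\times\C^r
\]
is analytic near $\gamma=0$.

\begin{lemma}\label{l:T}
$\mathcal T(\gamma)$ is invertible for $\gamma$ near $0$. For $v\in X_0$ and small $\gamma\neq0$ with $|\arg\gamma|<\pi/4$,
\begin{equation}\label{e:res}
(e^{T_0\gamma^2}-\Phi)^{-1}v=\mathcal T(\gamma)^{-1}(v,\mathbf M_\gamma v).
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:kernel} and~\ref{l:proj}, $\mathbf N_0$ maps $\ker(1-\Phi)$ isomorphically onto $\C^r$. So $\mathcal T(0)$ is injective, and its range is closed by Lemma~\ref{l:fred}. Hence $\mathcal T(\gamma)$ is bounded below, uniformly for small $\gamma$.

For $v$ and $\gamma$ as in the statement, \eqref{e:N} gives $\mathcal T(\gamma)(e^{T_0\gamma^2}-\Phi)^{-1}v=(v,\mathbf M_\gamma v)$. For small $\gamma>0$, these pairs are dense in $X_{-\eps}\times\C^r$. Otherwise a nontrivial combination of the components of $\mathbf M_\gamma$ would be bounded on $X_{-\eps}$. This is impossible, because their integral kernels are exponentials that grow faster than $e^{(\eta-\eps)\xi}$ and are linearly independent by \eqref{e:orth}.

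Thus $\mathcal T(\gamma)$ is invertible for small $\gamma>0$, with uniformly bounded inverse. It follows that $\mathcal T(\gamma)$ is invertible at and near $0$, and \eqref{e:res} holds.
\end{proof}

\subsection{Decay estimates}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
By \eqref{e:W}, periodicity, and density, it suffices to estimate $\Phi^{n-1}v$ for $n\geq1$ and compactly supported $v$, with $\langle\Delta\rangle$ comparable to $n$. We have
\[
\Phi^{n-1}v=\frac{T_0}{2\pi i}\int_{1-i\pi/T_0}^{1+i\pi/T_0}e^{nT_0\lambda}(e^{T_0\lambda}-\Phi)^{-1}v\,d\lambda.
\]
The integrand is $2\pi i/T_0$-periodic. Lemma~\ref{l:kernel} continues it across the imaginary axis away from $0$. Formula \eqref{e:res} continues it, with values in $X_{-\eps}$, to a slit disk $|\lambda|\leq\lambda_1$, where $\gamma=\sqrt\lambda$.

For a small fixed $\theta_1>0$, we deform the contour into two parts. The inner part $\mathcal C_n$ consists of the arc $|\lambda|=\lambda_1/n$, $|\arg\lambda|\leq\pi/2+\theta_1$, and the rays $\arg\lambda=\pm(\pi/2+\theta_1)$, $\lambda_1/n\leq|\lambda|\leq\lambda_1$. The outer part consists of two vertical segments on $\Re\lambda=-\lambda_1\sin\theta_1$, along which $e^{T_0\lambda}-\Phi$ is invertible on $X_0$.

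By norm continuity in the weight, the resolvent on the vertical segments is uniformly bounded in $\|\cdot\|_{-b}$ if $b_0\leq\eps$ is small. These segments contribute $\rO(e^{-\theta n}\|v\|_{-b})$. On the inner part,
\[
\int_{\mathcal C_n}|e^{nT_0\lambda}||\gamma|^j\,|d\lambda|\lesssim n^{-1-j/2},\qquad\int_{\mathcal C_n}e^{nT_0\lambda}d\lambda=\rO(e^{-\theta n}).
\]
A function that is bounded and analytic in $\gamma$ near $0$ therefore contributes $\rO(n^{-3/2})$. The right side of \eqref{e:res} is such a function, with bound $C\|v\|_\eps$. This proves \eqref{e:dec1}.

For \eqref{e:dec2}, we write
\[
\mathcal T(\gamma)^{-1}(v,\mathbf M_\gamma v)=\mathcal T(\gamma)^{-1}(v,0)+\mathcal T(0)^{-1}(0,\mathbf M_\gamma v)+\rO(|\gamma||\mathbf M_\gamma v|).
\]
If $b_0$ is small, then \eqref{e:M} and \eqref{e:sector} give $|\mathbf M_\gamma v|\lesssim|\gamma|^{-1/2}\|v\|_{-b}$ on $\mathcal C_n$. The first term is analytic and contributes $\rO(n^{-3/2}\|v\|_{-\eps})$. The second lies in $\ker(1-\Phi)$ and contributes $\rO(n^{-3/4}\|v\|_{-b})$. The third contributes $\rO(n^{-5/4}\|v\|_{-b})$. Taking real parts completes the proof.
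\end{proof}

\section{Stability of the wake}\label{s:wake}

This section applies to pulled and pushed fronts. We work in the frame of the wave train, writing $x$ for $x-c_pt$. We set $\Pt(\partial)=\PP(\partial)+c_p\partial$ and $\Lwt=\Pt(\partial)+f'(p)$.

\subsection{Wave trains with a driven phase}

The next result allows the phase $s(t)$ on the right to be unbounded. It requires only that $\dot s$ be small and square integrable, as is the case for a logarithmic drift.

\begin{prop}\label{p:forced}
Let $s$ and $x_f$ be $C^1$ functions on $[0,t_*]$. Let $\tilde u$, with $\tilde u-p(\cdot-s\chi)\in C_tH^{8m}\cap C_t^1H^{2m}$, satisfy
\begin{equation}\label{e:forced}
\tilde u_t=\Pt(\partial_x)\tilde u+f(\tilde u)-\dot s\,\chi(x-x_f)\tilde u_x+F,\qquad\tilde u=p(x-s)\ \text{ for }x\geq x_f+1.
\end{equation}
Set $\mathsf F=|\dot s|+\|F\|_{H^{2m}}$ and
\[
J=s(0)^2+\|\tilde u(0)-p(\cdot-s(0)\chi)\|_{H^{2m}}^2+\int_0^{t_*}\mathsf F^2\,dt.
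\]
If $J+\sup|\dot s|$ is sufficiently small, independently of $t_*$ and $x_f$, then there is a function $\phi$ with
\[
\|\phi_x(t)\|_\infty+\|\tilde u(t)-p(\cdot+\phi(t))\|_\infty\lesssim J^{1/2}.
\]
If the assumptions hold on $[0,\infty)$, the left side tends to $0$ as $t\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: nearby wave trains and critical modes.} Write $\nabla=(1-q)^{-1}\partial_z$. Since $0$ is an algebraically simple eigenvalue of $\Lwt(0)$, the implicit function theorem gives, for small constant $q$, smooth families $P(z;q)$ and $\Gamma(q)$, with $P$ $L$-periodic in $z$, such that
\begin{equation}\label{e:family}
\Gamma(q)\nabla P=\Pt(\nabla)P+f(P),\qquad P(\cdot;0)=p,\quad\Gamma(0)=0.
\end{equation}
Here we use $c_p\neq0$ if $n_2>0$. Let $p_1=\partial_qP(\cdot;0)$. Differentiating \eqref{e:family} in $q$ gives $\Gamma'(0)p'=\Lwt p_1+\Pt'(\partial)p'$. Hence
\[
\Lwt(\ell)(p'+i\ell p_1)=i\ell\,\Gamma'(0)p'+\rO(\ell^2).
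\]
Fix a small $\ell_0>0$. For $|\ell|\leq\ell_0$, the spectral projection of $p'+i\ell p_1$ is thus an eigenfunction $\varphi(\ell)=p'+i\ell p_1+\rO(\ell^2)$. Moreover, $\lwt(\ell)=i\ell\Gamma'(0)-\ell^2\mathsf D(\ell)$ with $\mathsf D$ bounded and $\Re\mathsf D\geq\theta$. We also write $\mathsf D$ for the corresponding Fourier multiplier.

Let $\mathcal B\subset L^2(\R)$ be the space of real functions with Fourier support in $[-\ell_0,\ell_0]$. All Sobolev norms are equivalent on $\mathcal B$. For $\psi\in\mathcal B$, put
\[
E\psi=\frac1{2\pi}\int e^{i\ell z}\varphi(z;\ell)\hat\psi(\ell)\,d\ell=p'\psi+p_1\psi_z+E_2\psi_{zz},
\]
where $E_2:\mathcal B\to H^j$ is bounded for every $j$. Then $\Lwt E\psi=E(\Gamma'(0)\psi_z+\mathsf D\psi_{zz})$. Let $E^\dagger:L^2\to\mathcal B$ be the bounded operator for which $EE^\dagger$ is the spectral projection onto $\varphi(\ell)$ on the Bloch fibers $|\ell|\leq\ell_0$, and is zero on the other fibers. By Hypothesis~\ref{h:wake} and the properties of $e^{\Lwt(\ell)}$ noted in the proof of Lemma~\ref{l:asym}, $\Lwt-EE^\dagger$ generates an exponentially stable semigroup on $L^2$.

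For a function $H$ with $H_z\in L^2$, set $\Pi^\perp H=\mathcal F^{-1}(1_{|\ell|>\ell_0}\widehat{H_z}/(i\ell))$ and $\Pi H=H-\Pi^\perp H$. On $L^2$, $\Pi$ is the orthogonal projection onto $\mathcal B$. Also, $\|\Pi^\perp H\|_{H^j}\lesssim\|H_z\|_{H^j}$.

\emph{Step 2: the ansatz.} With $q=\psi_z$ and $b=\dot s\,\chi(z-\psi-x_f)$, define $v$ and $\psi$ by
\begin{align}
V(z,t)&:=\tilde u(z-\psi(z,t),t)=P(z;q)+E_2q_z+v,\label{e:ansatz}\\
\psi_t&=\Pi(\Gamma(q)-b)+\mathsf Dq_z+E^\dagger v,\qquad\psi(0)=-s(0)\Pi\chi.\label{e:psi}
\end{align}
After eliminating $v$ by \eqref{e:ansatz}, \eqref{e:psi} is a locally Lipschitz ordinary differential equation for $\psi+s\Pi\chi\in\mathcal B$. Its solution has $q\in\mathcal B$ and continues as long as $\|q\|+\|v\|$ is small. Initially, $\|q\|+\|v\|_{H^{2m}}\lesssim J^{1/2}$.

We work on the maximal interval on which $\|q\|+\|v\|_{H^{2m}}+|\dot s|\leq\delta_3$, for a small fixed $\delta_3$, and set
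\[
\mathcal D^2=\|q_z\|^2+\|v\|_{H^{2m}}^2.
\]
Let $\rho=\psi_t+b-\Gamma(q)=\mathsf Dq_z+E^\dagger v-\Pi^\perp(\Gamma(q)-b)$. We have $\Pi^\perp q=0$ and $\|\partial_z(\Gamma(q)-\Gamma'(0)q)\|_{H^j}\lesssim\delta_3\|q_z\|$. Hence, in every $H^j$,
\begin{equation}\label{e:rho}
\begin{aligned}
\rho&=\mathsf Dq_z+E^\dagger v+\rO(\delta_3\|q_z\|+|\dot s|),\\
q_t&=\Gamma'(0)q_z+\partial_z(\mathsf Dq_z+E^\dagger v)+\rO(\delta_3\|q_z\|+|\dot s|).
\end{aligned}
\end{equation}
Equation \eqref{e:forced} becomes $V_t+(\psi_t+b)\nabla V=\Pt(\nabla)V+f(V)+F(z-\psi,t)$. Equivalently,
\begin{equation}\label{e:v}
v_t=\Pt(\nabla)v-(\Gamma(q)+\rho)\nabla v+f(V)-f(V-v)+G,
\end{equation}
where
\begin{align*}
G={}&\big[\Pt(\nabla)P-\Gamma(q)\nabla P+f(P)\big]+\big(\Pt(\nabla)-(\Gamma(q)+\rho)\nabla\big)E_2q_z\\
&+f(P+E_2q_z)-f(P)-\rho\nabla P-P_qq_t-E_2q_{zt}+F(z-\psi,t).
\end{align*}
Here $\nabla$ acts on both arguments of $P(z;q(z,t))$. The bracket is a smooth function of $z,q,q_z,\dots,\partial_z^{2m}q$ that is periodic in $z$. By \eqref{e:family}, it vanishes when all derivatives of $q$ vanish. Thus every term of $G$ other than $F$ contains a factor $\rho$ or a derivative of $q$, and
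\begin{equation}\label{e:G}
\|G\|_{H^{2m}}\lesssim\|q_z\|+\|v\|+\mathsf F.
\end{equation}

For the same reason, and by \eqref{e:rho}, the right side of \eqref{e:v} differs from its part linear in $(q,v)$ by $\rO(\delta_3\mathcal D+\mathsf F)$ in $L^2$. To identify this linear part, set $b=F=0$ and take $\psi\in\mathcal B$. The part of $\nabla^jp$ that is linear in $\psi$ is $\partial^j(p'\psi)-\psi\,\partial^jp'$. Since $\Lwt p'=0$, the linearized equation for $V$ is
\[
(\partial_t-\Lwt)(E\psi+v)=0.
\]
The linearization of \eqref{e:psi} gives $(\partial_t-\Lwt)E\psi=EE^\dagger v$. The terms linear in $q$ therefore cancel for $q\in\partial_z\mathcal B$, and by density for all $q\in\mathcal B$. We conclude that
\begin{equation}\label{e:vlin}
\|v_t-(\Lwt-EE^\dagger)v\|\lesssim\delta_3\mathcal D+\mathsf F.
\end{equation}

\emph{Step 3: estimates for $v$.} Let $I=\int\mathcal D^2dt$ and $I_0=\int\|v\|^2dt$. Exponential stability, \eqref{e:vlin}, and Young's inequality give
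\begin{equation}\label{e:I0}
I_0\lesssim J+\delta_3^2I.
\end{equation}
Next, take the $H^{2m}$ inner product of \eqref{e:v} with $v$. By G\aa rding's inequality, $\PP(\nabla)v$ contributes at most $-\theta\|v^1\|_{H^{3m}}^2+C\|v\|^2$. The transport term has the scalar coefficient $(c_p-\Gamma(q)-\rho)/(1-q)$, whose derivatives are $\rO(\delta_3)$. After integration by parts it contributes $\rO(\delta_3\|v\|_{H^{2m}}^2)$. The reaction term contributes at most $-\gamma_0\|v^2\|_{H^{2m}}^2+C\|v^1\|_{H^{2m}}\|v\|_{H^{2m}}$. Interpolating $\|v^1\|_{H^{2m}}$ between $L^2$ and $H^{3m}$ and using \eqref{e:G}, we obtain
\begin{equation}\label{e:damp}
\frac{d}{dt}\|v\|_{H^{2m}}^2+\theta\|v\|_{H^{2m}}^2\lesssim\|v\|^2+\|q_z\|^2+\mathsf F^2.
\end{equation}

\emph{Step 4: the estimate for $q$.} Differentiate \eqref{e:psi} in $z$ and take the inner product with $q=\Pi q$. Since $\int q\,\partial_z\Gamma(q)\,dz=0$,
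\[
\frac12\frac{d}{dt}\|q\|^2+\theta\|q_z\|^2\leq C\|q_z\|\|v\|+\Big|\int q\,b_z\,dz\Big|.
\]
To bound the last term, let $z_f-\psi(z_f)=x_f+1$. For $z\geq z_f$, \eqref{e:forced} and \eqref{e:ansatz} give
\[
p(z-\psi(z)-s)=P(z;q(z))+\rO(\mathcal D).
\]
Choose $z_1\in[z_f,z_f+2L]$ such that $x_1=z_1-\psi(z_1)-s$ maximizes $|p'|$. Subtract this identity at $z_1$ from the one at $z_1+L$. Since $|q(z_1+L)-q(z_1)|\lesssim\|q_z\|$, we get
\[
|p(x_1-\bar q)-p(x_1)|\lesssim\mathcal D,\qquad\bar q=\int_{z_1}^{z_1+L}q\,dz=\rO(\delta_3).
\]
As $p'(x_1)\neq0$, this implies $|\bar q|\lesssim\mathcal D$. Consequently $|q|\lesssim\mathcal D$ within bounded distance of $z_f$, in particular on the support of $b_z$. Since $\int|b_z|=|\dot s|$,
\begin{equation}\label{e:q}
\frac{d}{dt}\|q\|^2+\theta\|q_z\|^2\lesssim\|v\|^2+\mathsf F\mathcal D.
\end{equation}

\emph{Step 5: conclusion.} Integrating \eqref{e:q} and then \eqref{e:damp}, and using \eqref{e:I0}, we find
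\[
\sup_t\big(\|q\|^2+\|v\|_{H^{2m}}^2\big)+I\lesssim J+\delta_3^2I+(JI)^{1/2}.
\]
For small $\delta_3$ the left side is therefore $\rO(J)$. If $J+\sup|\dot s|$ is small, the maximal interval is all of $[0,t_*]$.

Let $x\mapsto x+\phi(x,t)$ be the inverse of $z\mapsto z-\psi(z,t)$. Then $\phi_x=q/(1-q)$, and the quantity to be estimated is $\rO(\|q\|_\infty+\mathcal D)=\rO(J^{1/2})$. On $[0,\infty)$, the function $\mathcal D^2$ is integrable, and $\frac{d}{dt}\mathcal D^2\lesssim\mathcal D^2+\mathsf F^2$ by \eqref{e:rho} and \eqref{e:damp}. Hence $\mathcal D\to0$, and $\|q\|_\infty^2\leq2\|q\|\|q_z\|\to0$.
\end{proof}

\subsection{Coupling to the front}

Let $g(t)$ and $d(t)$ be as in Lemma~\ref{l:mod}. From here on, $v=u-U_g$ and $y=\xi-\sigma(t)$. Far behind the front, $v$ need not be small, because the phase has drifted. The next result shows that $|v|^2$ is nevertheless small compared with $v$ in the weighted norms.

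\begin{prop}\label{p:nonlin}
Let $\delta$ be sufficiently small. Suppose that $d\leq\delta$ on $[0,t_*]$ and that
\begin{equation}\label{e:small}
|g(0)|^2+\|u_0-U(0)\|_{H^{2m}(-\infty,2)}^2+\int_0^{t_*}d^{9/5}\,dt\leq\delta^2.
\end{equation}
Then, on $[0,t_*]$,
\begin{equation}\label{e:nonlin}
|u|\leq K-1,\qquad|v|\lesssim\big(d/\varpi_{-\eps}(y)\big)^{2/3},\qquad\big\||v|^2\big\|_{\eps,\sigma}\lesssim\delta^{1/3}d.
\end{equation}
If the assumptions hold on $[0,\infty)$, then \eqref{e:wakeconv} holds for any $\sigma_*(t)=\sigma(t)+\rO(1)$.
\end{prop}

\begin{proof}
Since $|u_0|\leq K-1$, by continuity we may assume that $|u|\leq K$, so that Lemma~\ref{l:reg} applies. A function with bounded $W^{1,\infty}$ norm satisfies $\|v\|_{L^\infty}\lesssim\|v\|_{L^2}^{2/3}$ on unit intervals. This gives the second bound.

The wave train behind $U_g$ is $p_g=p(x-s)$, where $s=\sigma-(c-c_p)\vartheta$. With $\chi_-=1-\chi(y)$, define
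\[
\tilde u=p_g+\chi_-v,\qquad x_f=(c-c_p)t+\sigma.
\]
A direct computation shows that $\tilde u$ satisfies \eqref{e:forced} with
\begin{align*}
F={}&\dot s\,\chi(y)\partial_x(\chi_-v)-\chi_-\,\dot g\cdot\partial_g(U_g-p_g)+(\partial_t\chi_-)v-[\Pt,\chi_-]v\\
&+\chi_-\big(f(U_g+v)-f(U_g)\big)-\big(f(p_g+\chi_-v)-f(p_g)\big).
\end{align*}
This vanishes for $y\geq1$. For $y\leq0$, the second line is a bilinear expression in $U_g-p_g$ and $v$, with coefficients bounded in $W^{40m,\infty}$. By \eqref{e:left},
\[
\mathsf F\lesssim|\dot g|+\|e^{\mu y}v\|_{H^{4m}(y\leq1)}\lesssim d^{9/10}.
\]
In the last step we interpolated between $L^2$, where the norm is $\rO(d)$ because $\kappa\leq\mu$, and $H^{40m}$, where it is bounded. The initial terms in $J$ are bounded by the first two terms in \eqref{e:small}, again by \eqref{e:left}. So Proposition~\ref{p:forced} applies with $J\lesssim\delta^2$. For $y\leq0$ we have $u=\tilde u+U_g-p_g$. Together with the second bound for $y\geq0$, this gives $|u|\leq K-1$, and it also gives \eqref{e:wakeconv}.

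It remains to prove the third bound, for which we may assume $d>0$. Define $R\geq0$ by $de^{\kappa R}=\delta$. The second bound and $\eps\leq\eta/8$ give
\[
e^{2\eps\max(y,0)}|v|\lesssim\delta^{2/3}\qquad\text{for }y\geq-R-L.
\]
The region $y\geq-R$ therefore contributes $\rO(\delta^{2/3}d)$. For $y\leq0$ we have $v=\tilde u-p_g$, so Proposition~\ref{p:forced} gives $|v(y-L)-v(y)|\lesssim\delta$. Hence $|v|\lesssim\delta^{2/3}+\delta|y+R|$ for $y\leq-R$. This region contributes $\rO(\delta^{4/3}e^{-\kappa R})=\rO(\delta^{1/3}d)$.
\end{proof}

\section{Pulled selection}\label{s:pulled}

We now prove Theorem~\ref{t:pulled}, working in the coordinate $\xi$. Let $\tau=T+t$ and $w=T^{-3/2}e^{\eta\xi}u$. Fix a small $k_1>0$ such that $\Re\Lambda(k)\leq-\theta k^2$ for real $|k|\leq k_1$, and such that $k_1<|k_0|$ if $k_0\neq0$. For these $k$, define
\[
Q(k,t)=r\,e^{-i\omega t}\e^*(k)\hat w(k_0+k,t),\qquad a(t)=\frac{i}{2\sqrt\pi}\,\partial_kQ(0,t).
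\]
We will see that $a(t)(1+Dt/T)^{-3/2}$ is the coefficient of the linear term in the tail of $u$. The front with the same coefficient is $U_{g_0(t)}$, where $g_0=(\sigma_0,\vartheta_0)$ is defined by
\begin{equation}\label{e:g0}
\beta(g_0(t))=\log a(t)-\tfrac32\log(1+Dt/T).
\end{equation}
In the rigid case $D$ is real and $Q(-k)=\overline{Q(k)}$, so $a$ is real as well. The proof is a continuity argument for the bounds
\begin{equation}\label{e:boot}
|a(t)-1|\leq\tfrac12,\qquad|g(t)-g_0(t)|\leq\tau^{-5/16},\qquad d(t)\leq\tau^{-3/5},\qquad0\leq t\leq t_*.
\end{equation}

By \eqref{e:data} and \eqref{e:mod}, $|g(0)|+d(0)\lesssim1/T$. Under \eqref{e:boot}, the left side of \eqref{e:small} is thus $\rO(T^{-2/25})$. For large $T$, Proposition~\ref{p:nonlin} applies with $\delta=T^{-1/30}$. Also, $e^{\eta\sigma}$ and $e^{\eta\sigma_0}$ are comparable to $(T/\tau)^{3/2}$, so $-C\log\tau\leq\sigma,\sigma_0\leq C$.

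\subsection{Expansions in the leading edge}

\begin{prop}\label{p:edge}
We have $a(0)=1+\rO(T^{-1/2})$. If \eqref{e:boot} holds and $T$ is large, then $|\dot a|\lesssim\tau^{-3/2}\log\tau$. For $t\in[0,t_*]$ with $t\geq\tau^{2/3}$, and for $0<b\leq\eps$, we then also have
\begin{equation}\label{e:edge}
\|u(t)-U_{g_0(t)}(t)\|_{-b,\sigma_0(t)}\lesssim\tau^{1/100}b^{-1/2}+\tau^{-1}b^{-7/2}.
\end{equation}
\end{prop}

The proof uses the following elementary bound twice.

\begin{lemma}\label{l:ode}
Let $\dot Y=\lambda Y+H$ with $\Re\lambda\leq-\theta k^2$. Suppose that, for some $j\geq0$,
\[
|Y(0)|\lesssim|k|\langle\sqrt Tk\rangle^{-3},\qquad|H(t)|\lesssim\tau^{-3/2}(\log\tau)^j\min(1,\sqrt\tau|k|).
\]
Then $|Y(t)|\lesssim(\log\tau)^{j+1}|k|\langle\sqrt\tau k\rangle^{-3}$.
\end{lemma}

\begin{proof}
For the initial term, use $e^{-\theta tk^2}\langle\sqrt Tk\rangle^{-3}\lesssim\langle\sqrt\tau k\rangle^{-3}$. In the Duhamel integral, the times $t'$ with $T+t'\leq\tau/2$ contribute $\rO(e^{-\theta\tau k^2/2}|k|(\log\tau)^{j+1})$. The remaining times contribute $\rO(\tau^{-3/2}(\log\tau)^j\min(1,\sqrt\tau|k|)\min(\tau,k^{-2}))$. Both satisfy the claimed bound.
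\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:edge}]
\emph{Step 1: the data.} By \eqref{e:tail} and \eqref{e:data},
\[
T^{3/2}w(\xi,0)=1_{\xi>0}\,\Re\big[(\xi\e_0+\e_1)e^{ik_0\xi}\big]e^{-\xi^2/(4T)}+w_{\rm loc},\qquad\|\langle\xi\rangle^3w_{\rm loc}\|\lesssim1.
\]
The functions $G_j(k)=\int_0^\infty\xi^je^{-\xi^2/4-ik\xi}d\xi$ satisfy $|G_j|\lesssim\langle k\rangle^{-1-j}$ and $G_j'=-iG_{j+1}$. For $|k|\leq k_1$ we obtain
\begin{equation}\label{e:Q0}
Q(k,0)=T^{-1/2}G_1(\sqrt Tk)+Q_1(k),\qquad|\partial_k^jQ_1|\lesssim T^{-1+j/2}\langle\sqrt Tk\rangle^{-1-j},\quad j=0,1,2.
\end{equation}
Terms of size $T^{-3/2}$ in $C^2$ satisfy the bound on $Q_1$. When $r=2$ and $k_0\neq0$, the conjugate terms are of this size. When $r=2$ and $k_0=0$, the leading conjugate term carries a factor $\rO(k)$ by \eqref{e:orth}, so it also belongs to $Q_1$. Since
\begin{equation}\label{e:odd}
G_1(k)-G_1(-k)=-4i\sqrt\pi\,ke^{-k^2},
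\end{equation}
we get $a(0)=1+\rO(T^{-1/2})$.

\emph{Step 2: the nonlinearity is a localized source.} On the whole line,
\[
w_t=A(-i\partial_\xi)w+\mathcal N,\qquad\mathcal N=T^{-3/2}e^{\eta\xi}(f(u)-f'(0)u).
\]
By \eqref{e:nonlin}, $|u|\lesssim\min(1,e^{-7\eta y/12})$. Hence $|\mathcal N|\lesssim\tau^{-3/2}e^{-\eta|y|/6}$, and
\begin{equation}\label{e:Q}
Q_t=\Lambda(k)Q+n(k,t),\qquad|\partial_k^jn|\lesssim\tau^{-3/2}(\log\tau)^j,\quad j=0,1,2.
\end{equation}
Since $\Lambda(0)=\Lambda'(0)=0$, this gives the bound on $\dot a$.

Let $\zeta\in C_c^\infty(-k_1,k_1)$ be real and even, with $\zeta=1$ near $0$. The multipliers $e^{tA(k)}$ are uniformly bounded, so $\|w(t)\|\lesssim1$. They decay exponentially once the critical modes near $\pm k_0$ are removed. For $t\geq\tau^{2/3}$, Duhamel's formula therefore gives
\begin{equation}\label{e:split}
w=\Re\big[e^{i(k_0\xi+\omega t)}\mathcal F^{-1}(\zeta\,\e\,Q)\big]+w_{\rm s},\qquad\|w_{\rm s}\|\lesssim\tau^{-3/2}.
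\end{equation}

\emph{Step 3: the envelope is small on the left.} The envelope $B=\mathcal F^{-1}(\zeta Q)$ is the convolution of $e^{-i(k_0\xi+\omega t)}w$ with a fixed Schwartz function. Since $|w|\lesssim e^{\eta\xi}$ and $\|w\|\lesssim1$,
\begin{equation}\label{e:Bleft}
|B(\xi,t)|\lesssim\tau^{-2}\qquad\text{for }\xi\leq\xi_1:=-\tau^{1/200}.
\end{equation}
Let $Y=Q(k,t)-Q(0,t)e^{t\Lambda(k)-Tk^2}$. It solves
\[
\dot Y=\Lambda(k)Y+n(k,t)-n(0,t)e^{t\Lambda(k)-Tk^2}.
\]
By \eqref{e:Q0} and \eqref{e:Q}, Lemma~\ref{l:ode} applies with $j=0$, and so $\int|\zeta Y|\,dk\lesssim\tau^{-1}\log\tau$. Furthermore,
\[
\mathcal F^{-1}\big(\zeta e^{t\Lambda-Tk^2}\big)(\xi_1)=(4\pi(T+Dt))^{-1/2}+\rO(\tau^{-1}|\xi_1|),
\]
which has modulus at least $\theta\tau^{-1/2}$. Evaluating $B$ at $\xi_1$ and using \eqref{e:Bleft}, we find $|Q(0,t)|\lesssim\tau^{-1/2}\log\tau$. With the bound on $Y$, this yields
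\begin{equation}\label{e:Qbound}
|Q(k,t)|\lesssim\tau^{-1/2}\langle\sqrt\tau k\rangle^{-2}\log\tau,\qquad\int|k\zeta Q|\,dk\lesssim\tau^{-3/2}(\log\tau)^2
\end{equation}
on $[0,t_*]$. The integral bounds both $\|B_\xi\|_\infty$ and $\|\mathcal F^{-1}(\zeta\e Q)-B\e_0\|_\infty$. In particular, \eqref{e:Bleft} implies
\begin{equation}\label{e:Bneg}
|B(\xi,t)|\lesssim\tau^{-3/2+1/100}\qquad\text{for }\xi\leq0.
\end{equation}

\emph{Step 4: the odd part of the envelope.} The function $\tilde Q=(Q(k,t)-Q(-k,t))/k$ satisfies $\tilde Q(0,t)=-4i\sqrt\pi\,a(t)$ and
\[
\tilde Q_t=-Dk^2\tilde Q+\frac{n(k,t)-n(-k,t)}{k}+\rO\big(k^2|Q(k,t)|+k^2|Q(-k,t)|\big).
\]
Now let $Y=\tilde Q(k,t)-\tilde Q(0,t)e^{-(T+Dt)k^2}$. By \eqref{e:Q} and \eqref{e:Qbound},
\[
|\dot Y+Dk^2Y|\lesssim\tau^{-3/2}\big(|k|(\log\tau)^2+\min(1,\tau k^2)\log\tau\big).
\]
By \eqref{e:odd}, only $Q_1$ contributes to $Y(0)$. So \eqref{e:Q0} gives $|Y(0)|\lesssim|k|\langle\sqrt Tk\rangle^{-3}$; we use $j=1,2$ for $\sqrt T|k|\leq1$ and $j=0,1$ otherwise. Lemma~\ref{l:ode}, with $j=2$, gives $\int|k\zeta Y|\,dk\lesssim\tau^{-3/2}(\log\tau)^4$.

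The function
\[
\Psi(\xi,t)=(T+Dt)^{-3/2}\,\xi\,e^{-\xi^2/(4(T+Dt))}
\]
has the Fourier transform $-4i\sqrt\pi\,ke^{-(T+Dt)k^2}$. We have therefore shown that
\[
B(\xi,t)-B(-\xi,t)=a(t)\Psi(\xi,t)+\rO(\tau^{-3/2}(\log\tau)^4).
\]
Combining this with \eqref{e:split} and \eqref{e:Bneg}, and writing $\xi_+=\max(\xi,0)$, we obtain
\begin{equation}\label{e:w}
w=\Re\big[a\Psi(\xi_+,t)\e_0e^{i(k_0\xi+\omega t)}\big]+\rO(\tau^{-3/2+1/100})+w_{\rm s},
\end{equation}
uniformly in $\xi$.

\emph{Step 5: comparison with the front.} Let $y_0=\xi-\sigma_0$. For $y_0\geq0$, \eqref{e:tail} and \eqref{e:g0} give
\[
T^{-3/2}e^{\eta\xi}U_{g_0}=\Re\big[a(T+Dt)^{-3/2}\xi_+\e_0e^{i(k_0\xi+\omega t)}\big]+\rO(\tau^{-3/2}\log\tau).
\]
Subtract this from \eqref{e:w} and multiply by $T^{3/2}e^{-\eta\sigma_0}\lesssim\tau^{3/2}$. The result is
\[
e^{\eta y_0}|u-U_{g_0}|\lesssim\tau^{1/100}+y_0^3/\tau+\tau^{3/2}|w_{\rm s}|,\qquad y_0\geq0.
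\]
For $y_0\leq0$, the difference $u-U_{g_0}$ is bounded. Taking the weighted norm gives \eqref{e:edge}.
\end{proof}

\subsection{Matching with the core}

The error in \eqref{e:edge} is not small. It becomes small near the front after the linearized equation has acted for a time $\tau^{2/3}$. Over such a time $g_0$ changes very little, so we may linearize at one fixed translate.

\begin{proof}[Proof of Theorem~\ref{t:pulled}]
For large $T$, the bounds \eqref{e:boot} hold strictly at $t=0$. Assume that they hold on $[0,t_*]$. By Proposition~\ref{p:edge},
\begin{equation}\label{e:a}
|a(t)-1|\lesssim T^{-1/2}\log T,\qquad|g_0(0)|\lesssim T^{-1/2},\qquad|\dot g_0|\lesssim\tau^{-1}.
\end{equation}
Fix $t\in[0,t_*]$. We choose an earlier time $t_0$ and a constant shift $\bar g$ by
\[
(t_0,\bar g)=\begin{cases}(0,\,0)&\text{if }t\leq2\tau^{2/3},\\(t-\tau^{2/3},\,g_0(t_0))&\text{otherwise.}\end{cases}
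\]
For $t'\in[t_0,t]$, $T+t'$ is comparable to $\tau$, and
\begin{equation}\label{e:frozen}
|g_0(t')-\bar g|\lesssim\tau^{-1/3},\qquad|g(t')-\bar g|\lesssim\tau^{-5/16}.
\end{equation}
We center all norms at $\bar\sigma$. Let $\bar S$ and $\bar Z_h$ be the linearized evolution and the translation modes of $U_{\bar g}$. By translation invariance, Proposition~\ref{p:lin} holds for them with the same constants.

Put $\bar v=u-U_{\bar g}$. The nonlinear term $f(u)-f(U_{\bar g})-f'(U_{\bar g})\bar v$ is bounded by $C|v|^2+C|U_g-U_{\bar g}|^2$. By \eqref{e:nonlin} and \eqref{e:frozen}, its $X_\eps$ norm on $[t_0,t]$ is at most
\[
C\big(T^{-1/90}\tau^{-3/5}+\tau^{-5/8}\big)\lesssim T^{-1/90}\tau^{-3/5}.
\]
The rate in \eqref{e:dec1} is integrable, so Duhamel's formula gives
\begin{equation}\label{e:duh}
\|\bar v(t)-\bar S(t,t_0)\bar v(t_0)\|_{-\eps}\lesssim T^{-1/90}\tau^{-3/5}.
\end{equation}

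Let $\Delta=t-t_0$ and $b=b_0\langle\Delta\rangle^{-1/2}$. If $t_0>0$, then $t_0\geq\tau^{2/3}=\Delta$, and \eqref{e:edge} gives $\|\bar v(t_0)\|_{-b}\lesssim\tau^{1/6+1/100}$. If $t_0=0$, then $\tau\leq2T$ and $\Delta\leq2\tau^{2/3}$, and \eqref{e:data} gives $\|\bar v(0)\|_{-b}\lesssim\langle\Delta\rangle^{7/4}/\tau$. In both cases \eqref{e:dec2} provides $h\in\R^r$ with
\[
|h|\lesssim\tau^{-1/3+1/100},\qquad\|\bar S(t,t_0)\bar v(t_0)-\bar Z_h(t)\|_{-\eps}\lesssim\tau^{-2/3+1/100}\leq\tau^{-5/8}.
\]
Also, $\|U_{\bar g+h}-U_{\bar g}-\bar Z_h\|_{-\eps}\lesssim|h|^2\lesssim\tau^{-5/8}$. With \eqref{e:duh}, this shows that
\[
\|u(t)-U_{\bar g+h}(t)\|_{-\eps}\lesssim T^{-1/90}\tau^{-3/5}.
\]
By \eqref{e:frozen}, $|g(t)-\bar g-h|\leq\delta_2$. We may thus apply \eqref{e:mod} with $g'=\bar g+h$, and obtain
\[
d(t)\lesssim T^{-1/90}\tau^{-3/5},\qquad|g(t)-g_0(t)|\lesssim\tau^{-1/3+1/100}.
\]
Since $\frac13-\frac1{100}>\frac5{16}$, these bounds and \eqref{e:a} strictly improve \eqref{e:boot} for large $T$. Since also $|u|\leq K-1$, the solution is global, and \eqref{e:boot} holds for all $t\geq0$.

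By Proposition~\ref{p:edge}, $a(t)=a_\infty+\rO(t^{-1/2}\log t)$, where $a_\infty\neq0$. Hence, for some constant $\beta_\infty$,
\[
\beta(g(t))=-\tfrac32\log t+\beta_\infty+\rO(t^{-5/16}),\qquad t\to\infty.
\]
As $\Re\beta(g)=\eta\sigma$ and $\Im\beta(g)=\omega\vartheta-k_0\sigma$, this says that $g=g_*+\rO(t^{-5/16})$ with $g_*$ as in the theorem. By \eqref{e:nonlin}, $|u-U_g|=\rO(t^{-2/5})$ on every half-line $y\geq-R$. This proves \eqref{e:conv}. Proposition~\ref{p:nonlin} gives \eqref{e:wakeconv}.
\end{proof}

\section{Pushed selection}\label{s:pushed}

For pushed fronts, a spectral gap replaces Section~\ref{s:linear} and the analysis of the leading edge. Recall that $\eps=0$ in this case.

\begin{proof}[Proof of Theorem~\ref{t:pushed}]
By Lemma~\ref{l:fred} and continuity of the index, $z-\Phi$ is Fredholm of index zero on $X_0$ for all $|z|\geq1$. By Hypothesis~\ref{h:pushed}, $1$ is an isolated semisimple eigenvalue, and the rest of the spectrum lies in a disk of radius less than $1$. So there is $\theta_2>0$ such that every real $v\in X_0$ admits $h\in\R^r$ with
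\begin{equation}\label{e:gap}
|h|\lesssim\|v\|_0,\qquad\|S(t,t_0)v-Z_h(t)\|_0\lesssim e^{-2\theta_2(t-t_0)}\|v\|_0.
\end{equation}

Let $\|v_0\|_{\mathcal X}\leq\delta^3$, so that $|g(0)|+d(0)\lesssim\delta^3$. Assume that $d(t)\leq\delta^2e^{-\theta_2t}$ on $[0,t_*]$. For small $\delta$, Proposition~\ref{p:nonlin} applies. Fix $\Delta\geq1$, and for $t\in[0,t_*]$ let $t_0=\max(0,t-\Delta)$ and $\bar g=g(t_0)$. On $[t_0,t]$ we have $|g-\bar g|\lesssim\Delta\sup_{[t_0,t]}d$.

We apply Duhamel's formula to $u-U_{\bar g}$ as in Section~\ref{s:pulled}. By \eqref{e:gap} the linearized evolution is bounded, so by \eqref{e:nonlin} the nonlinear terms contribute at most $C_\Delta\delta^{1/3}\sup_{[t_0,t]}d$. We decompose the linear term by \eqref{e:gap} and use \eqref{e:mod} with $g'=\bar g+h$. This gives
\[
d(t)\leq Ce^{-2\theta_2(t-t_0)}d(t_0)+C_\Delta\delta^{1/3}\sup_{[t_0,t]}d\leq\big(Ce^{-\theta_2\Delta}+C\delta+C_\Delta'\delta^{1/3}\big)\delta^2e^{-\theta_2t},
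\]
where $C$ is independent of $\Delta$. Choosing first $\Delta$ large and then $\delta$ small makes the factor in parentheses less than $1$. The solution is therefore global, and $d$ decays exponentially. Since $|\dot g|\lesssim d$, $g$ converges exponentially to some $g_*$. Proposition~\ref{p:nonlin} gives the remaining claims.
\end{proof}

\section{Applications}\label{s:appl}

\paragraph{The FitzHugh--Nagumo system.} In this paragraph only, $a,\gamma,\eps$ denote the parameters in
\begin{equation}\label{e:fhn}
u_t=u_{xx}+u(u-a)(1-u)-w,\qquad w_t=\eps(u-\gamma w-a).
\end{equation}
After shifting the unstable state $(a,0)$ to the origin, this has the form \eqref{e:sys}. Fix $(3-\sqrt5)/6<a<\frac12$ and $0<\gamma<4$, and let $\eps>0$ be sufficiently small. We quote the following facts from Avery, Carter, de Rijk, and Scheel \cite[Theorems~1.1 and~2.1]{ACRSspec}. The existence statement goes back to Carter and Scheel \cite{CS}.
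\begin{itemize}
\item[(a)] There is a rigid front $U$ with speed $c=c_{\rm lin}=2\sqrt{a(1-a)}+\rO(\eps)$. It converges exponentially to a wave train as $\xi\to-\infty$. As $\xi\to\infty$, $U=(\xi\e_0+\e_1)e^{-\eta\xi}+\rO(e^{-(\eta+\mu)\xi})$, with $\e_0\neq0$ and $\eta=\eta_{\rm lin}$.
\item[(b)] The dispersion relation of the unstable state in the comoving frame satisfies $d_c(\lambda,\nu-\eta)=-d_{10}\lambda+d_{02}\nu^2+\rO(\nu^3,\lambda^2,\lambda\nu)$ with $d_{10}d_{02}>0$. In the weight $e^{\eta\xi}$, the spectrum of this state lies in $\{\Re\lambda<0\}\cup\{0\}$.
\item[(c)] The wave train satisfies the first two sentences of Hypothesis~\ref{h:wake}.
\item[(d)] In the weight $\max(1,e^{\eta\xi})$, the linearization at $U$ has no eigenvalue with $\Re\lambda\geq0$, and no nonzero bounded solution at $\lambda=0$.
\end{itemize}

\begin{corollary}
For these parameters, the pulled pattern-forming front of \eqref{e:fhn} is selected. All conclusions of Theorem~\ref{t:pulled} hold, with front position $c_{\rm lin}t-\frac{3}{2\eta_{\rm lin}}\log t+\sigma_\infty+\mathrm{o}(1)$.
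\end{corollary}

\begin{proof}
Fact (a) gives Hypotheses~\ref{h:front} and~\ref{h:pulled}(ii); inserting the tail into the equation shows that $A(0)\e_0=0$. The real cubic $d_c(0,\cdot)$ has the double root $-\eta$, so its third root is real. Hence $A(k)$ is singular only at $k=0$, and (b) gives Hypothesis~\ref{h:pulled}(i).

Next we check that $c_g<c$. The eigenvalue problem at the wave train is a periodic first-order system in $\C^3$. At $\lambda=0$, one Floquet exponent is zero. Another has positive real part, because $U$ approaches the periodic orbit exponentially in backward $\xi$. The third has negative real part, because the trace is $-c+\eps\gamma/c<0$. By (c), there is no imaginary exponent for $\Re\lambda\geq0$, $\lambda\neq0$. For such $\lambda$, two exponents have positive real part, as is seen by letting $\lambda\to\infty$. So the exponent $\nu_{\rm wt}(\lambda)$ that continues zero has $\nu_{\rm wt}'(0)\geq0$. Differentiating $\nu_{\rm wt}(\lwt(\ell))=i\ell$ gives $\nu_{\rm wt}'(0)(c-c_g)=1$. Thus $c_g<c$, and Hypothesis~\ref{h:wake} holds.

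Finally, let $e^{\lambda t}v(\xi)$ solve \eqref{e:lin} with $\Re\lambda\geq0$ and $\varpi_0v$ bounded, where $\kappa$ is small. By Lemma~\ref{l:asym}(i), no Floquet exponent has real part in $[-\kappa,0)$. The coefficients of the equation for $v$ converge exponentially at $\pm\infty$, so $v$ has the growth rates of the limiting systems. If $\lambda\neq0$, it follows that $\max(1,e^{\eta\xi})v$ decays exponentially at both ends. If $\lambda=0$, this function is bounded, since the exponent $0$ is simple. In both cases $v=0$ by (d). This is Hypothesis~\ref{h:pulled}(iii).
\end{proof}

\paragraph{The Ginzburg--Landau equation.} Consider
\begin{equation}\label{e:gl}
\mathcal A_t=\mathcal A_{xx}+\mathcal A-|\mathcal A|^2\mathcal A,\qquad\mathcal A\in\C.
\end{equation}
Let $\rho_*(x-2t)$ be the positive decreasing front connecting $1$ to $0$. It is classical that $e^\xi\rho_*(\xi)$ is, up to exponentially small terms, an affine function with positive slope as $\xi\to\infty$. Selection of this front from complex-valued steep data is stated as a conjecture in \cite[\S1.2]{AHSreview}. We obtain it for an open set of such data.

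\begin{corollary}
There is an $\mathcal X$-open set of complex-valued initial data, containing steep data, for which the solution of \eqref{e:gl} satisfies
\[
\sup_{y\geq-R}\big|\mathcal A\big(y+2t-\tfrac32\log t+x_\infty,t\big)-e^{i\varphi_\infty}\rho_*(y)\big|\to0\qquad\text{as }t\to\infty
\]
for every $R$. The constants $x_\infty,\varphi_\infty\in\R$ depend on the data.
\end{corollary}

\begin{proof}
The function $u=e^{ix}\mathcal A$ solves $u_t=u_{xx}-2iu_x-|u|^2u$, which we regard as a real system \eqref{e:sys}. It has the modulated front $U=\rho_*(\xi)e^{i(\xi+2t)}$, with $c=2$, $p=e^{ix}$, and $c_p=0$.

The Bloch eigenvalues are $-(\ell+j)^2$ and $-2-(\ell+j)^2$, $j\in\Z$, so Hypothesis~\ref{h:wake} holds with $c_g=0$. For $\eta=1$, the eigenvalues of $A(k)$ are $-(k\mp1)^2\pm2i$. So Hypothesis~\ref{h:pulled}(i)--(ii) holds with $k_0=1$, $\omega=2$, and $D=1$.

For (iii), write perturbations as $e^{i(\xi+2t)}e^{-\xi}(w_1+iw_2)$. The equations for $w_1$ and $w_2$ decouple. After Fourier expansion in time, we must consider bounded solutions of $w''=(\lambda+j\rho_*^2)w$ with $j\in\{1,3\}$ and $\Re\lambda\geq0$. These satisfy
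\[
(|w|^2)''=2|w'|^2+2(\Re\lambda+j\rho_*^2)|w|^2\geq0.
\]
A bounded convex function is constant, so $w=0$. Theorem~\ref{t:pulled} now applies. The claim follows because $2\vartheta_*-\sigma_*$ is constant.
\end{proof}

\section{Discussion}

Theorems~\ref{t:pulled} and~\ref{t:pushed} reduce the selection of a pattern-forming front to an existence problem and a spectral problem. The argument needs no decay rate in the wake. It is enough that the front forces the wake in a way that is square integrable in time.

Like the results of \cite{AS,ACR}, ours are local and one-sided. They concern an open set of data near a front with a modified tail, rather than all steep data. Some restriction is unavoidable at this level of generality, since one equation may have several selected fronts \cite{AHSreview}. Compactly supported data generate two fronts whose wakes meet, and we do not treat this interaction. The rate $t^{-5/16}$ and the regularity of the data are not optimized; the formal expansions in \cite{EvS,SSES} suggest the rate $t^{-1/2}$ in \eqref{e:conv}.

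Two degenerate situations lie outside our hypotheses. At the pushed-to-pulled transition of \cite{AHS}, the linear term in \eqref{e:tail} is absent and the bordered operator $\mathcal T(0)$ loses invertibility. If the wave train is unstable, as in spinodal decomposition, Proposition~\ref{p:forced} fails. One would then need to bound the speed of the secondary invasion behind the front.

\end{document}
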